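# Quantization of covolume and Siegel's problem in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected, absolutely almost simple, isotropic group over a local field of characteristic $p>0$. We prove a Gauss–Bonnet formula expressing the covolume of any lattice in $G$ as a finite sum of fractions with bounded denominators prime to $p$. We use it to determine the minimal covolume for every $G$ that splits over a tame extension, and hence for every $G$ when $p\ge5$. If $G$ is split, then for every type and every $q$ the covolume of every lattice is an integer multiple of that of $\mathbf G(\mathbb F_q[t])$. In rank at least two this is the only minimal lattice up to automorphism. The proofs use neither arithmeticity nor Tamagawa numbers.

## 1. Introduction

Let $F=\mathbb F_q((t^{-1}))$ have characteristic $p$, valuation ring $\mathcal O$ and maximal ideal $\mathfrak m$. Throughout, $\mathbf G$ is a simply connected, absolutely almost simple $F$-group of $F$-rank $r\ge1$, and $G=\mathbf G(F)$. Siegel's problem asks for the minimal covolume of a lattice in $G$ and for the lattices attaining it. Lubotzky [Lu90] asked whether these lattices are typically non-uniform.

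### Previous results

In characteristic zero the problem has been solved for particular groups, among them $\mathrm{SL}_2(\mathbb R)$ [Si], $\mathrm{SL}_n(\mathbb R)$ [Th], $\mathrm{Sp}_{2n}(\mathbb R)$ [DHK] and $p$-adic $\mathrm{SL}_2$ (completed in [Du]). In positive characteristic, the best results I know are the following.

* Lubotzky [Lu90] proved that $\mathrm{SL}_2(\mathbb F_q[t])$ has minimal covolume in $\mathrm{SL}_2(F)$.
* Salehi Golsefidy [SG09] proved that $\mathbf G(\mathbb F_q[t])$ is the unique minimal lattice, up to automorphism, when $\mathbf G$ is split of classical type and rank at least 2, or split of type $E_6$. He assumes $p>5$, and $q>9$ outside type $A$.
* Salehi Golsefidy [SG13] proved that minimal lattices are non-uniform for most $\mathbf G$, assuming Weil's conjecture on Tamagawa numbers (for which see now [GL]).
* The Kazhdan–Margulis theorem was proved for split groups in [SG09], and for general $\mathbf G$ in good characteristic by Gelander, Levit and Margulis [GLM].

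In higher rank, the work on minimal lattices relies on arithmeticity. That tool is unavailable in rank one, where non-arithmetic lattices are abundant [Lu91].

### New results

Let $X$ be the Bruhat–Tits building of $G$. For a facet $\sigma$, let $G_\sigma$ be its stabilizer and $G_\sigma^+$ the pro-unipotent radical of $G_\sigma$. The quotient $\bar G_\sigma=G_\sigma/G_\sigma^+$ is a finite reductive group. Write
$$|\bar G_\sigma|=q_\sigma m_\sigma,\qquad q_\sigma\text{ a power of }p,\quad p\nmid m_\sigma,$$
and put
$$m(G)=\max_\sigma m_\sigma,\qquad L(G)=\operatorname{lcm}_\sigma m_\sigma .$$
Let $\mu$ be the absolute value of Serre's Euler–Poincaré measure on $G$ (see §2.2).

For a group $H$, let $\mathcal S(H)$ be the poset of its nontrivial finite $p$-subgroups. For finite $H$, put $e(H)=1-\chi(\mathcal S(H))$, where $\chi$ is the Euler characteristic of the order complex.

**Theorem A (Gauss–Bonnet formula and quantization).** *For every lattice $\Gamma<G$,*
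$$(-1)^r\mu(\Gamma\backslash G)=\sum_{\sigma\in\Gamma\backslash X}(-1)^{\dim\sigma}\,\frac{e(\Gamma_\sigma)}{|\Gamma_\sigma|}.\tag{1}$$
*Only facets with $\Gamma\cap G_\sigma^+=1$ contribute, and they form finitely many $\Gamma$-orbits. Moreover:*

1. *$\mu(\Gamma\backslash G)$ is an integer multiple of $1/L(G)$. If $\mathbf G$ is quasi-split, then $L(G)=m(G)$.*
2. *There is a vertex $x$ with $\Gamma\cap G_x^+=1$.*

Part 2 is an explicit Kazhdan–Margulis theorem for lattices, valid in every positive characteristic.

Call $\mathbf G$ *tame* if it splits over a tamely ramified extension of $F$. This holds for all $\mathbf G$ if $p\ge5$, and for all inner forms of split groups whatever $p$ is.

**Theorem B (minimal covolume).** *Every lattice $\Gamma<G$ satisfies $\mu(\Gamma\backslash G)\ge 1/m(G)$. If $\mathbf G$ is tame, then*
$$\min_\Gamma\mu(\Gamma\backslash G)=\frac1{m(G)}.$$
*Unless $X$ is the trivalent tree, every lattice of covolume $1/m(G)$ is non-uniform.*

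For example, $m(G)=\prod_{i=2}^n(q^i-(-1)^i)$ for the unramified quasi-split group $\mathrm{SU}_n$. For $\mathrm{SL}_n(D)$, with $D$ a central division algebra of degree $d$, we have $m(G)=(q-1)^{-1}\prod_{i=1}^n(q^{di}-1)$.

**Theorem C (Chevalley groups).** *Let $\mathbf G$ be split, of any type, and let $q$ be any prime power. Let $d_1,\dots,d_r$ be the degrees of the Weyl group. The covolume of every lattice in $G$ is an integer multiple of*
$$\mu(\mathbf G(\mathbb F_q[t])\backslash G)=\prod_{i=1}^r\frac1{q^{d_i}-1}.$$
*If $r\ge2$, every lattice of this covolume is the image of $\mathbf G(\mathbb F_q[t])$ under a topological automorphism of $G$.*

I do not determine the exact minimum for wildly ramified groups, which occur only for $p=2,3$. I prove uniqueness only for split groups.

### Sources of the method

The use of Gille's theorem on unipotent subgroups comes from [SG09]. Separating stable from unstable simplices goes back to Serre's treatment of arithmetic subgroups of $\mathrm{GL}_2$ [Se80, II.2.9]. For $\mathrm{GL}_n$ it was developed by Quillen and Grayson [Gr] and by Böckle and Chinthalagiri Venkata [BCV]. Controlling denominators of Euler characteristics by posets of $p$-subgroups is Brown's idea [Br].

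Our main step is to show, for an arbitrary lattice, that the unstable part of $X$ has equivariant Euler characteristic zero.

## 2. Background

### 2.1. The building

We use the following facts from [BrT, Ti]. The building $X$ is a locally finite simplicial complex of dimension $r$. The group $G$ acts on it strongly transitively and preserves types. Facets are open simplices, and $\sigma\le\tau$ means that $\sigma$ is a face of $\tau$.

The group $G_\sigma^+$ is the largest normal pro-$p$ subgroup of $G_\sigma$. The quotient $\bar G_\sigma$ is the group of rational points of a connected reductive $\mathbb F_q$-group, whose spherical building is the link of $\sigma$. Its Sylow $p$-subgroups are the groups $G_D^+/G_\sigma^+$ for chambers $D\ge\sigma$.

Fix a chamber $C$, and let $W$ be the affine Weyl group, an irreducible Coxeter group with $r+1$ generators. A panel of type $i$ lies in $q_i+1$ chambers, where $q_i\ge q$. Put $q_w=q_{i_1}\cdots q_{i_\ell}$ for a reduced expression of $w$. For $\sigma\le C$, let $W_\sigma$ be its stabilizer in $W$, and set
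$$Z=\sum_{w\in W}q_w^{-1},\qquad Z_\sigma=\sum_{w\in W_\sigma}q_w^{-1}.$$
If $w_\sigma$ is the longest element of $W_\sigma$, the Bruhat decomposition gives
$$q_\sigma=q_{w_\sigma},\qquad [G_\sigma:G_C]=q_\sigma Z_\sigma=m_\sigma/m_C.\tag{2}$$
In particular, $m(G)$ is attained at a vertex.

### 2.2. The measure

Normalize Haar measure by $\mu(G_C)=1/Z$. For a lattice $\Gamma$ and $\sigma\le C$, we have
$$\sum_{\tau\in\Gamma\backslash G\sigma}\frac1{|\Gamma_\tau|}=\frac{\mu(\Gamma\backslash G)}{\mu(G_\sigma)}.$$
The identity $\sum_{\sigma\le C}(-1)^{\dim\sigma}/[G_\sigma:G_C]=(-1)^r/Z$ of [Se71, §3] therefore gives
$$(-1)^r\mu(\Gamma\backslash G)=\sum_{\sigma\in\Gamma\backslash X}\frac{(-1)^{\dim\sigma}}{|\Gamma_\sigma|},\tag{3}$$
and this series converges absolutely.

### 2.3. Congruence filtrations

For integers $n\ge0$, let $G_\sigma^{(n)}$ be the groups of Schneider and Stuhler [SS, I.2]. We write $G_x^{(n)}=G_\sigma^{(n)}$ for $x\in\sigma$. They have the following properties.

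* **(F1)** They form a decreasing sequence of open normal subgroups of $G_\sigma$ with trivial intersection. Also $G_\sigma^{(0)}=G_\sigma^+$ and $gG_\sigma^{(n)}g^{-1}=G_{g\sigma}^{(n)}$.
* **(F2)** If $\sigma\le\tau$, then $G_\sigma^{(n)}\subset G_\tau^{(n)}$.
* **(F3)** If $z$ lies on the geodesic $[x,y]$, then $G_x^{(n)}\cap G_y^{(n)}\subset G_z^{(n)}$.

To see (F3), take an apartment containing $x$ and $y$. By [SS, I.2.7], $G_x^{(n)}$ is a product, in the coordinates of the big cell, of one factor for each indivisible root $a$ and one factor independent of $x$. The factor for $a$ depends monotonically on $a(x)$. Since $a(z)$ lies between $a(x)$ and $a(y)$, the inclusion follows.

### 2.4. Finite $p$-subgroups

Gille's theorem [Gi, Theorem 2], combined with [BoT, Proposition 3.1], gives the following statement (see [SG09, §2]). It requires $\mathbf G$ to be simply connected.

* **(U)** For every finite $p$-subgroup $Q<G$, there is a parabolic $F$-subgroup $\mathbf P$ with $Q\subset R_u(\mathbf P)(F)$ and $N_G(Q)\subset\mathbf P(F)$.

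In particular, there is $a\in G$ such that $a^jua^{-j}\to1$ for all $u\in Q$.

### 2.5. Posets

We identify a poset with its order complex.

* **(P1)** Order-preserving maps $f\le g$ are homotopic. An order-preserving map $f:\mathcal P\to\mathcal Q$ is a homotopy equivalence if every $f^{-1}(\mathcal Q_{\ge y})$ is contractible [Q, 1.3 and 1.6].
* **(P2)** For a finite group $H$, the order of a Sylow $p$-subgroup divides $e(H)$ [Br]. If $H$ has a nontrivial normal $p$-subgroup, then $e(H)=0$ [Q, 2.4].
* **(P3)** If a set of facets is closed upwards, its order complex is a deformation retract of the union of those facets. This is the usual retraction inside the barycentric subdivision.

## 3. Proof of Theorem A

Fix a lattice $\Gamma$. Call $\sigma$ *semistable* if $\Gamma\cap G_\sigma^+=1$. Faces of semistable facets are semistable. For $n\ge0$, put
$$\mathcal P_n=\{\sigma:\Gamma\cap G_\sigma^{(n)}\ne1\}.$$
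These posets are $\Gamma$-invariant and closed upwards. They decrease with $n$. Their intersection is empty because each $\Gamma_\sigma$ is finite.

If $\sigma\notin\mathcal P_n$, then $|\Gamma_\sigma|\le[G_\sigma:G_\sigma^{(n)}]$, which is bounded independently of $\sigma$. By the absolute convergence of (3), only finitely many $\Gamma$-orbits of facets lie outside $\mathcal P_n$.

For a finite $p$-subgroup $Q<G$, put
$$D_n(Q)=\{x\in X:Q\subset G_x^{(n)}\}.$$
This is the union of an upward closed set of facets. It is convex by (F3). It is nonempty by (U), since some conjugate of $Q$ lies in the open subgroup $G_C^{(n)}$. Hence it is contractible.

**Lemma 3.1.** *The inclusion $\iota:\mathcal P_n\to\mathcal P_0$ is a homotopy equivalence.*

*Proof.* Define the order-preserving map $f_n:\mathcal P_n\to\mathcal S(\Gamma)$ by $f_n(\sigma)=\Gamma\cap G_\sigma^{(n)}$. The facets with $f_n(\sigma)\supset Q$ are exactly those in $D_n(Q)$. By (P3) and (P1), $f_n$ is a homotopy equivalence. Since $f_n\le f_0\iota$, the maps $f_n$ and $f_0\iota$ are homotopic. So $\iota$ is a homotopy equivalence. ∎

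Let $X'$ be the barycentric subdivision of $X$, whose simplices are chains of facets. For a $\Gamma$-invariant set $Y$ of simplices of $X'$, put
$$\chi_\Gamma(Y)=\sum_{c\in\Gamma\backslash Y}\frac{(-1)^{\dim c}}{|\Gamma_c|}.$$
Group the chains by their largest member $\sigma$. This shows that the series converges absolutely. Since $1-\chi(\partial\sigma)=(-1)^{\dim\sigma}$, it also shows that $\chi_\Gamma(X')$ equals the sum in (3).

Let $Y_n\subset X'$ be the order complex of $\mathcal P_n$.

**Proposition 3.2.** $\chi_\Gamma(Y_0)=0$.

*Proof.* By Lemma 3.1, the relative chain complex $C_*(Y_0,Y_n;\mathbb Q)$ is exact. Every simplex outside $Y_n$ has a member outside $\mathcal P_n$, so these simplices form finitely many orbits. Thus each term of the complex is a finite direct sum of modules $\mathbb Q[\Gamma/\Gamma_c]$. These are projective over $\mathbb Q\Gamma$ because $\Gamma_c$ is finite.

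Define the rank of a finitely generated projective $\mathbb Q\Gamma$-module to be the coefficient of $1\in\Gamma$ in the trace of an idempotent matrix representing it. This is an additive isomorphism invariant, and $\mathbb Q[\Gamma/\Gamma_c]$ has rank $1/|\Gamma_c|$. A bounded exact complex of projectives splits, so its alternating sum of ranks is zero. Therefore
$$\chi_\Gamma(Y_0)=\chi_\Gamma(Y_n)\quad\text{for all }n.$$
The right side tends to zero, because the series converges absolutely and $\bigcap_nY_n=\varnothing$. ∎

**Lemma 3.3.** *If $\sigma$ is semistable, then $\mathcal L_\sigma=\{\tau\in\mathcal P_0:\tau>\sigma\}$ is homotopy equivalent to $\mathcal S(\Gamma_\sigma)$.*

*Proof.* Consider the map $\tau\mapsto\Gamma\cap G_\tau^+$. Let $Q\in\mathcal S(\Gamma_\sigma)$. Since $\sigma$ is semistable, it does not lie in $D_0(Q)$. So the union of the $\tau\in\mathcal L_\sigma$ whose image contains $Q$ is the intersection of $D_0(Q)$ with the open star of $\sigma$.

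The open star is convex: an apartment containing two of its points contains $\sigma$, and open stars in an apartment are convex. The intersection is nonempty, because Sylow's theorem in $\bar G_\sigma$ gives a chamber $D\ge\sigma$ with $Q\subset G_D^+$. Now apply (P3) and (P1). ∎

### The formula and its consequences

By Proposition 3.2,
$$(-1)^r\mu(\Gamma\backslash G)=\chi_\Gamma(X'\smallsetminus Y_0).$$
A chain outside $Y_0$ has a largest semistable member $\sigma$. The chain consists of $\sigma$, a possibly empty chain of proper faces of $\sigma$, and a possibly empty chain in $\mathcal L_\sigma$. By Lemma 3.3, the total contribution of the orbit of $\sigma$ is
$$\frac{(1-\chi(\partial\sigma))\,(1-\chi(\mathcal L_\sigma))}{|\Gamma_\sigma|}=(-1)^{\dim\sigma}\frac{e(\Gamma_\sigma)}{|\Gamma_\sigma|}.$$
If $\sigma$ is not semistable, then $e(\Gamma_\sigma)=0$ by (P2). This proves (1).

The left side of (1) is nonzero, so there is a semistable facet, and hence a semistable vertex. This proves part 2.

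For semistable $\sigma$, the group $\Gamma_\sigma$ embeds in $\bar G_\sigma$. By (P2), the denominator of $e(\Gamma_\sigma)/|\Gamma_\sigma|$ is prime to $p$, so it divides $m_\sigma$. Hence $L(G)\,\mu(\Gamma\backslash G)$ is an integer. The next lemma completes the proof of Theorem A.

**Lemma 3.4.** *If $\mathbf G$ is quasi-split, there is a vertex $y$ such that $m_\sigma$ divides $m_y$ for all $\sigma$. If $\mathbf G$ is split, then $m_\sigma=m(G)$ exactly when $\sigma$ is a special vertex.*

*Proof.* Choose a maximal $F$-split torus whose apartment contains $C$. Enlarge it to an $F$-torus that is maximal split over the maximal unramified extension $F^{\rm ur}$ [BrT, II, 5.1.12]. The reduction of this torus is a maximal torus in the reductive quotient at every $\sigma\le C$.

Let $V$ be its rational character space and $\phi$ the finite-order automorphism of $V$ induced by Frobenius. The absolute Weyl group $\mathsf W_\sigma$ of the reductive quotient is a $\phi$-stable reflection subgroup of the finite Weyl group $\mathsf W$ of $\mathbf G$ over $F^{\rm ur}$. Since $\mathbf G$ is quasi-split, $C$ has a vertex $y$ that stays special over $F^{\rm ur}$, so $\mathsf W_y=\mathsf W$.

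Steinberg's order formula [St68, §11] says that $m_\sigma=\prod_i(q^{d_i}-\epsilon_i)$. Here $d_i$ and $\epsilon_i$ are the degrees and $\phi$-eigenvalues of basic invariants of $\mathsf W_\sigma$. In each degree the $\epsilon_i$ are roots of unity, closed under inversion. The graded trace of $\phi$ on $\operatorname{Sym}(V)^{\mathsf W_\sigma}$ is the rational function $\prod_i(1-\epsilon_iz^{d_i})^{-1}$, whose value at $z=q$ is therefore $\pm1/m_\sigma$.

Let $\mathcal H$ be the coinvariant algebra of $\mathsf W$. By Chevalley's theorem,
$$\operatorname{Sym}(V)^{\mathsf W_\sigma}\cong\operatorname{Sym}(V)^{\mathsf W}\otimes\mathcal H^{\mathsf W_\sigma},$$
compatibly with $\phi$. So $\pm m_y/m_\sigma$ is the value at $q$ of the graded trace of $\phi$ on $\mathcal H^{\mathsf W_\sigma}$. That trace is a polynomial with integer coefficients, which proves the divisibility.

In the split case $\phi=1$. The polynomial then has nonnegative coefficients, constant term $1$, and coefficient sum $[\mathsf W:\mathsf W_\sigma]$. Its value at $q$ is $1$ exactly when $\mathsf W_\sigma=\mathsf W$. ∎

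## 4. The lower bound and the case of equality

We first show that a semistable edge forces the covolume to be large.

**Lemma 4.1.** *Every edge $\sigma\le C$ has a vertex $y$ with $Z/Z_y\le q_y/q_\sigma$. The inequality is strict unless $X$ is the trivalent tree.*

*Proof.* Suppose $r=1$, and let $q_0\le q_1$ be the two parameters. Take $y$ with $q_y=q_1$. Then $q_\sigma=1$ and
$$Z/Z_y=q_1\,\frac{q_0+1}{q_0q_1-1}\le q_1,$$
with equality only if $q_0=q_1=2$.

Now let $r\ge2$. Put $b=2$ if $r=2$, $b=3$ if $3\le r\le5$, and $b=4$ if $r\ge6$. We prove two claims.

*Claim 1: $Z/Z_y<2^b$ for every vertex $y$.*

The quotient $Z/Z_y$ is the sum of $q_w^{-1}\le2^{-\ell(w)}$ over the minimal coset representatives of $W/W_y$. Let $e_1,\dots,e_r$ be the exponents of the finite Weyl group attached to $W$, and $d_1,\dots,d_r$ the degrees of $W_y$. The product formulas for the Poincaré series of finite and affine Weyl groups [Bo] give
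$$Z/Z_y\le\prod_{i=1}^r\frac{1-2^{-e_i-1}}{1-2^{-e_i}}\cdot\prod_{i=1}^r\frac1{1-2^{-d_i}}=:\Pi_1\Pi_2 .$$

The exponents of an irreducible Weyl group are distinct, except in type $D_{2k}$. There one exponent, at least $3$, is repeated, and $2$ is not an exponent. Replacing one copy of the repeated exponent by $2$, or of the repeated degree by $3$, only increases these products.

Thus $\Pi_1$ is less than the telescoping product over all $e\ge1$, which equals $2$. Similarly, each irreducible component of $W_y$ contributes less than $\prod_{d\ge2}(1-2^{-d})^{-1}<2$ to $\Pi_2$.

Each component has exactly one degree equal to $2$. There are at most three components, except in type $\tilde D_4$, where there can be four. Hence:

* if $r=2$, then $\Pi_2\le(4/3)^2<2$;
* if $3\le r\le5$, then $\Pi_2\le(4/3)^4(8/7)<4$;
* if $r\ge6$, then $\Pi_2<8$.

This proves Claim 1.

*Claim 2: some vertex $y$ of $\sigma$ has $\ell(w_y)-\ell(w_\sigma)\ge b$.*

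Write the set of nodes of the affine diagram as $J\sqcup\{i,j\}$, where $J$ generates $W_\sigma$. The two vertices of $\sigma$ correspond to $J\cup\{i\}$ and $J\cup\{j\}$. Let $k_i$ be the size of the connected component of $i$ in $J\cup\{i\}$, and define $k_j$ likewise.

For the first vertex, the length difference counts the positive roots of $W_y$ whose support contains $i$. It is at least $k_i$, since every path starting at $i$ is the support of a root. Every component of $J$ is adjacent to $i$ or $j$, so $k_i+k_j\ge r+1$.

This proves the claim except when $r=3$ and $k_i=k_j=2$. In that case the diagram is a path with middle nodes $i,j$, so it is $\tilde C_3$. Then $W_y$ has type $B_2\times A_1$ and $W_\sigma$ has type $A_1\times A_1$, so the difference is $3$.

Claim 2 gives $q_y/q_\sigma\ge2^b$, and the lemma follows. ∎

**Proposition 4.2.** *Every lattice $\Gamma$ has $\mu(\Gamma\backslash G)\ge1/m(G)$. Suppose that equality holds and $X$ is not the trivalent tree. Then the semistable facets form the orbit of a single vertex $y$, we have $m_y=m(G)$, and $\Gamma_y\to\bar G_y$ is an isomorphism. Moreover, $\Gamma$ is non-uniform.*

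*Proof.* Suppose an edge $\sigma$ is semistable. After conjugating $\Gamma$, assume $\sigma\le C$. Then $G_\sigma^+$ injects into $\Gamma\backslash G$. With $y$ as in Lemma 4.1, formula (2) gives
$$\mu(\Gamma\backslash G)\ge\mu(G_\sigma^+)=\frac1{m_Cq_\sigma Z}=\frac{q_y/q_\sigma}{Z/Z_y}\cdot\frac1{m_y}\ge\frac1{m(G)}.$$
The last inequality is strict unless $X$ is the trivalent tree.

Otherwise all semistable facets are vertices. For such a vertex $y$, the poset $\mathcal L_y$ is the whole link. By the Solomon–Tits theorem, the link is homotopy equivalent to a wedge of $q_y$ spheres of dimension $r-1$. So $e(\Gamma_y)=(-1)^rq_y$, and (1) becomes a sum of positive terms:
$$\mu(\Gamma\backslash G)=\sum_{\substack{y\in\Gamma\backslash X\\ y\text{ semistable}}}\frac{[\bar G_y:\Gamma_y]}{m_y}.$$
This gives the bound and the description of equality.

In the case of equality, $\Gamma$ contains an element of order $p$. By (U), its $G$-conjugacy class accumulates at $1$. Elements of uniform lattices have closed conjugacy classes, so $\Gamma$ is non-uniform. ∎

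## 5. Lattices attaining the bound

The following proposition completes the proof of Theorem B.

**Proposition 5.1.** *Let $\mathbf G$ be tame and let $y$ be a vertex of $X$. There is a lattice $\Lambda_y$ with $\mu(\Lambda_y\backslash G)\le1/m_y$. If $\mathbf G$ is split and $G_y=\mathbf G(\mathcal O)$, one can take $\Lambda_y=\mathbf G(\mathbb F_q[t])$.*

These lattices are opposite parahoric subgroups of twisted loop groups. Descent to Laurent polynomials is familiar (compare [PZ]), and the covolume count is the one used for Kac–Moody lattices in [CG, Ré]. We give a proof that covers all tame forms.

*Proof.* **Step 1: descent.** Let $\mathbf S$ be a maximal $F$-split torus whose apartment $A$ contains $y$. Enlarge it to an $F$-torus that is maximal split over $F^{\rm ur}$, and let $\mathbf T$ be the centralizer of the latter. Over $F^{\rm ur}$, the group $\mathbf G$ is quasi-split and $\mathbf T$ is a maximal torus of a Borel subgroup. So $\mathbf T$ splits over a tame extension of $F$.

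We may take this extension to be Galois, of the form $E=k((s^{-1}))$, with $k$ finite, $s^e=t$ and $p\nmid e$. The group $\Theta=\operatorname{Gal}(E/F)$ preserves each line $ks^j$, and hence the ring $R=k[s,s^{-1}]$.

Let $\mathbf H$ be the split simply connected $\mathbb F_q$-group of the same type as $\mathbf G$, with split maximal torus $\mathbf T_0$. Let $\mathbf N=\operatorname{Aut}(\mathbf H,\mathbf T_0)$, whose identity component is the adjoint torus $\mathbf T_{\rm ad}$. The pair $(\mathbf G,\mathbf T)$ is the twist of $(\mathbf H,\mathbf T_0)$ by a cocycle $z:\Theta\to\mathbf N(E)$. Since $E^\times=R^\times\times(1+\mathfrak m_E)$, there is a $\Theta$-stable decomposition
$$\mathbf N(E)=T_1\rtimes\mathbf N(R),\qquad T_1=X_*(\mathbf T_{\rm ad})\otimes(1+\mathfrak m_E).$$

Let $z^0$ be the projection of $z$ to $\mathbf N(R)$. The module $T_1$, twisted by $z^0$, has a complete filtration whose quotients are $k$-vector spaces with semilinear $\Theta$-action. These quotients have trivial $H^1$, by Hilbert 90 and because the inertia group has order prime to $p$. Hence $z$ is cohomologous to $z^0$, and we may assume $z=z^0$.

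Now $G=\mathbf H(E)^\Theta$ for a twisted action that preserves $\mathbf H(R)$. On the apartment $V=X_*(\mathbf T_0)\otimes\mathbb R$, the group $\Theta$ acts by rational affine maps. By tame descent [Pr], $X$ is the set of $\Theta$-fixed points in the building of $\mathbf H(E)$. Tame descent for the centralizer of $\mathbf S$ shows that $V^\Theta\subset A$. Both are affine spaces of dimension $r$, so $A=V^\Theta$.

**Step 2: opposite parahorics.** For rational $x\in V$, choose $N$ with $Nx$ integral and put $s^x=(Nx)(s^{1/N})$. Define
$$P_x=\mathbf H(E)\cap s^x\mathbf H(k[[s^{-1/N}]])s^{-x},\qquad P_x^-=\mathbf H(R)\cap s^x\mathbf H(k[s^{1/N}])s^{-x}.$$
The group $P_x$ is the stabilizer of $x$ in $\mathbf H(E)$. The group $M_x=P_x\cap P_x^-$ is finite.

Take a faithful representation of $\mathbf H$ with a basis of weight vectors of weights $\lambda_i$. Then $g\in\mathbf H(E)$ lies in $P_x$ if and only if all exponents of $s$ in each entry $g_{ij}$ are at most $\langle\lambda_i-\lambda_j,x\rangle$. It lies in $P_x^-$ if and only if they are all at least this number. Comparing exponents gives, for rational $c,x$, rational $\varepsilon>0$ and $x'=x+\varepsilon(x-c)$,
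$$P_c^-\cap P_x\subset P_{x'},\qquad M_x\cap P_{x'}\subset P_c^-.\tag{4}$$

Reduction modulo $s^{-1/N}$, conjugated by $s^x$, keeps only the term of exponent $\langle\lambda_i-\lambda_j,x\rangle$ in each $g_{ij}$. It is therefore a retraction $P_x\to M_x$, with pro-$p$ kernel $P_x^+$.

The groups $P_x$, $P_x^-$ and $P_x^+$ are stable under the untwisted Galois action, by their description in matrices. By their definitions, they depend equivariantly on $x$ under $\mathbf N(k)$ and under the elements $s^\lambda\in\mathbf T_{\rm ad}(R)$. These elements generate $\mathbf N(R)$. So for rational $x\in A$, all three groups are stable under the twisted action. Taking fixed points gives $G_x=M_x^\Theta\ltimes(P_x^+)^\Theta$, and hence
$$G_x=M_x^\Theta\,G_x^+.\tag{5}$$

Put $\Lambda_x=(P_x^-)^\Theta$. This group is discrete, since $\Lambda_x\cap G_x=M_x^\Theta$ is finite. In the split case we can take $E=F$, and then $\Lambda_0=\mathbf G(\mathbb F_q[t])$.

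**Step 3: counting.** We may assume $y\le C\subset A$. Choose a rational point $c\in C$ close to $y$. Since exponents are integers, $\Lambda_c\subset\Lambda_y$ if $c$ is close enough.

Let $\pi$ be a panel of $A$ of type $i$, and let $x\in\pi$ be rational. Let $D,D'$ be the two chambers of $A$ at $\pi$, with $D$ on the same side as $c$. For small $\varepsilon$, the point $x'$ lies in $D'$. By the first inclusion in (4), $(\Lambda_c)_\pi$ fixes $D'$. By the second inclusion and (5), it acts transitively on the other $q_i$ chambers at $\pi$, because $G_{D'}$ does.

Induction along galleries now shows that every chamber of $X$ is $\Lambda_c$-equivalent to a chamber of $A$, and that
$$|(\Lambda_c)_{wC}|=q_w\,|(\Lambda_c)_C|\ge q_w m_C.$$
The last inequality is (5) at $c$. Therefore
$$\mu(\Lambda_c\backslash G)\le\frac1Z\sum_{w\in W}\frac1{q_wm_C}=\frac1{m_C}.$$

By (5), the subgroup $M_y^\Theta$ of $\Lambda_y$ is transitive on the $m_y/m_C$ chambers at $y$. By (4), $M_y^\Theta\cap\Lambda_c$ fixes one of them. So $[\Lambda_y:\Lambda_c]\ge m_y/m_C$, which gives $\mu(\Lambda_y\backslash G)\le1/m_y$. ∎

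## 6. Proof of Theorem C

Let $\mathbf G$ be split. Lemma 3.4 gives $L(G)=m(G)=\prod_i(q^{d_i}-1)$. The first assertion of Theorem C follows from Theorem A and Proposition 5.1. It remains to prove uniqueness when $r\ge2$.

Fix a pinning over $\mathbb F_q$, with opposite Borel subgroups $\mathbf B=\mathbf T\mathbf U$ and $\mathbf B^-=\mathbf T\mathbf U^-$. Write $U_\alpha=u_\alpha(F)$ for the root groups and $\theta$ for the highest root. Let $y$ be the vertex with $G_y=\mathbf G(\mathcal O)$, and let $G_1=G_y^+$ be the kernel of reduction.

We use the commutator relations of [St67]. We also use two generation results from there: the groups $u_{\pm\alpha}(\mathbb F_q)$ with $\alpha$ simple generate $\mathbf G(\mathbb F_q)$, and the root elements generate $\mathbf G(\mathbb F_q[t])$.

Every parabolic $F$-subgroup is $\mathbf G(\mathcal O)$-conjugate to a standard one. It therefore has a *reduction*, a parabolic $\mathbb F_q$-subgroup of the same type. Integral points of the parabolic and of its unipotent radical reduce into the reduction and its unipotent radical, respectively.

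**Lemma 6.1.** *Suppose $Q<\mathbf G(\mathcal O)$ reduces isomorphically onto a Sylow $p$-subgroup of $\mathbf G(\mathbb F_q)$. Then $Q$ lies in exactly one Borel $F$-subgroup, and that subgroup contains $N_G(Q)$.*

*Proof.* Existence follows from (U). Suppose $Q$ lies in two Borel $F$-subgroups. Being a $p$-group, it lies in both unipotent radicals. With respect to a common split maximal torus, some simple root of the first is negative for the second. So $Q$ lies in the unipotent radical of a non-minimal parabolic. Its reduction is then too small to be a Sylow subgroup, a contradiction. The last assertion follows from uniqueness. ∎

**Lemma 6.2.** *If $g\in G_1$ centralizes $u_\alpha(\mathbb F_q)$ for all roots $\alpha$ with $\langle\alpha,\theta^\vee\rangle\ge0$, then $g\in U_\theta$.*

*Proof.* The element $g$ centralizes $\mathbf U(\mathbb F_q)$, so it lies in $\mathbf B(F)$ by Lemma 6.1. Its torus component lies in $G_1$. It is killed by every simple root $\alpha$, since $g$ commutes with $u_\alpha(1)$, so it is central. The centre of $G$ has order prime to $p$, so this component is trivial. Thus $g\in\mathbf U(F)$.

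For $\alpha\perp\theta$, the element $g$ commutes with the Weyl element $u_\alpha(1)u_{-\alpha}(-1)u_\alpha(1)$. Hence $g$ lies in the product of the $U_\beta$ with $\langle\beta,\theta^\vee\rangle>0$. Modulo its central subgroup $U_\theta$, this product is the direct sum of the $U_\beta$ with $\langle\beta,\theta^\vee\rangle=1$. Let $a_\beta$ be the coordinates of $g$ in this sum. We show that they vanish.

Fix such a root $\beta$, and put $n=\langle\theta,\beta^\vee\rangle\in\{1,2,3\}$. The $\beta$-string through $\theta$ is $\theta,\theta-\beta,\dots,\theta-n\beta$. Therefore
$$1=[g,u_{\theta-\beta}(1)]=u_\theta(\pm na_\beta).$$
So $na_\beta=0$, and in particular $a_\beta=0$ for long $\beta$.

If $\beta$ is short, then $\alpha=\theta-2\beta$ is a root orthogonal to $\theta$. Conjugation by $u_\alpha(1)$ changes the coordinate $a_{\theta-\beta}$ by $\pm(n-1)a_\beta$. In type $G_2$ there is also a term from the long root $\beta-\alpha$, whose coordinate is already zero. Thus $(n-1)a_\beta=0$ as well, and $a_\beta=0$. ∎

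Now let $\Gamma$ have covolume $1/m(G)$. The adjoint group is transitive on special vertices. By Proposition 4.2 and Lemma 3.4, we may therefore assume that the semistable facets form the orbit $\Gamma y$, and that $M=\Gamma\cap\mathbf G(\mathcal O)$ reduces isomorphically onto $\mathbf G(\mathbb F_q)$.

### Step 1. We may assume $M=\mathbf G(\mathbb F_q)$

For an $\mathbb F_q$-subgroup $\mathbf K\subset\mathbf G$, let $M_{\mathbf K}$ be the preimage of $\mathbf K(\mathbb F_q)$ in $M$. The Borel subgroups containing $M_{\mathbf U}$ and $M_{\mathbf U^-}$ reduce to $\mathbf B$ and $\mathbf B^-$. Conjugating by $G_1$, we may assume the first is $\mathbf B$. Since $G_1=(\mathbf U(F)\cap G_1)(\mathbf B^-(F)\cap G_1)$, we may also assume the second is $\mathbf B^-$.

Let $\alpha$ be simple, and let $\mathbf P\supset\mathbf B$ be the parabolic whose only negative root is $-\alpha$. Apply (U) to $M_{R_u(\mathbf P)}$. We obtain a parabolic $\mathbf P'$ containing $M_{\mathbf P}$, whose unipotent radical contains $M_{R_u(\mathbf P)}$. These two inclusions force the reduction of $\mathbf P'$ to be $\mathbf P$. So $\mathbf P'$ has the same type as $\mathbf P$.

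The $p$-group $M_{\mathbf U}$ lies in a Borel $F$-subgroup of $\mathbf P'$, because its image in the Levi quotient is a $p$-subgroup of $\mathrm{SL}_2(F)$. By Lemma 6.1, that Borel subgroup is $\mathbf B$. Hence $\mathbf P'=\mathbf P$.

The lift of $u_{-\alpha}(\mathbb F_q)$ to $M$ therefore lies in $\mathbf P(F)\cap\mathbf U^-(F)=U_{-\alpha}$. By symmetry, the lift of $u_\alpha(\mathbb F_q)$ lies in $U_\alpha$. Write these lifts as $u_{\pm\alpha}(I_{\pm\alpha})$, where $I_{\pm\alpha}\subset\mathcal O$ reduces bijectively onto $\mathbb F_q$.

Conjugating by an $\mathcal O$-point of the adjoint torus, arrange that $1\in I_\alpha$ for every simple $\alpha$. For $a\in I_\alpha$ and $b\in I_{-\alpha}$, the element $u_\alpha(a)u_{-\alpha}(b)$ of $\mathrm{SL}_2(F)$ has finite order. So its trace $2+ab$ lies in $\mathbb F_q$. Taking $a=1$ gives $I_{-\alpha}=\mathbb F_q$, and then $b=1$ gives $I_\alpha=\mathbb F_q$. Thus $M=\mathbf G(\mathbb F_q)$.

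### Step 2. We may also assume $u_\theta(t)\in\Gamma$

Let $C$ be the chamber on which all simple roots are positive and $\theta<1$. Let $\pi$ be its panel in the wall $\theta=1$. Since $\mathbf U(\mathcal O)\subset G_\pi^+\subset G_C^+$, we have $\Gamma\cap G_\pi^+=\mathbf U(\mathbb F_q)$. This subgroup is normal in $\Gamma_\pi$, so Lemma 6.1 gives $\Gamma_\pi\subset\mathbf B(F)$.

The element $h=u_\theta(t)$ fixes $\pi$ and centralizes $\mathbf U(F)$. The $p$-group $\Gamma\cap hG_1h^{-1}$ fixes $\pi$, so it lies in
$$\mathbf U(F)\cap hG_1h^{-1}=\mathbf U(F)\cap G_1.$$
As $\Gamma\cap G_1=1$, this $p$-group is trivial. Hence $hy$ is semistable, and $hy=\gamma y$ for some $\gamma\in\Gamma$. Multiplying $\gamma$ on the right by an element of $M$, we can write $\gamma=hg$ with $g\in G_1$.

Let $z\in u_\alpha(\mathbb F_q)$, where $\langle\alpha,\theta^\vee\rangle\ge0$. Then $z$ commutes with $h$, so
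$$g^{-1}zg=\gamma^{-1}z\gamma\in\Gamma\cap\mathbf G(\mathcal O)=M.$$
This element has the same reduction as $z$, so it equals $z$. By Lemma 6.2, $\gamma=u_\theta(t')$ with $t'\in t+\mathfrak m$.

There is a continuous $\mathbb F_q$-automorphism of $F$ sending $t'$ to $t$. The induced automorphism of $G$ fixes $M$. After applying it, $u_\theta(t)\in\Gamma$.

### Step 3. $\Gamma$ equals $\Delta=\mathbf G(\mathbb F_q[t])$

The set $\{a\in\mathbb F_q[t]:u_\alpha(a)\in\Gamma\}$ is an additive group. Conjugation by $M$ shows that it depends only on the length of $\alpha$, and that it is stable under multiplication by squares in $\mathbb F_q$. Every element of $\mathbb F_q$ is a sum of squares, so this set is an $\mathbb F_q$-subspace. Call it $A_{\rm l}$ for long roots and $A_{\rm s}$ for short roots.

Both spaces contain $1$, and $t\in A_{\rm l}$. If both equal $\mathbb F_q[t]$, then $\Gamma\supset\Delta$, and equality of covolumes gives $\Gamma=\Delta$.

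*Types $A,D,E$.* The relation $[u_\alpha(a),u_\beta(b)]=u_{\alpha+\beta}(\pm ab)$ in a subsystem $A_2$ shows that $A_{\rm l}$ is a ring. So $A_{\rm l}=\mathbb F_q[t]$.

*Types $B,C,F$.* In a subsystem $B_2$ with simple roots $\alpha$ (short) and $\beta$ (long),
$$[u_\alpha(a),u_\beta(b)]=u_{\alpha+\beta}(\pm ab)\,u_{2\alpha+\beta}(\pm a^2b).$$
Taking $a=1$ gives $A_{\rm l}\subset A_{\rm s}$. Taking $a=t$ and $b=t^n$ then shows that $t^n,t^{n+1}\in A_{\rm l}$ implies $t^{n+2}\in A_{\rm l}$. So both spaces equal $\mathbb F_q[t]$.

*Type $G_2$ with $q>2$.* For every $q$, the long roots form a subsystem $A_2$, so $A_{\rm l}=\mathbb F_q[t]$. For the simple roots $\alpha$ (short) and $\beta$ (long), and $a,b\in\mathbb F_q[t]$, we have with fixed signs
$$[u_\alpha(a),u_\beta(b)]=u_{\alpha+\beta}(\pm ab)\,u_{2\alpha+\beta}(\pm a^2b)\cdot(\text{long root elements of }\Delta).\tag{6}$$
Choose $a\in\mathbb F_q\smallsetminus\{0,1\}$. Dividing (6) for $(a,b)$ by (6) for $(1,ab)$ shows that $(a^2-a)b\in A_{\rm s}$ for all $b$. So $A_{\rm s}=\mathbb F_q[t]$.

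*Type $G_2$ with $q=2$.* Put $\Gamma'=\Gamma\cap\Delta$. Take $a=1$ in (6) and conjugate by the Weyl group. This shows that $u_\delta(v)u_{\delta'}(v)\in\Gamma'$ whenever $\delta,\delta'$ are short roots at angle $60^\circ$ and $v\in\mathbb F_2[t]$. So the coset $c(v)=\Gamma'u_\delta(v)$ does not depend on the short root $\delta$.

Right multiplication by a short root element with parameter $w$ sends $c(v)$ to $c(v+w)$. A long root element fixes each $c(v)$, because it commutes with the root group of an orthogonal short root. Hence the $c(v)$ exhaust $\Gamma'\backslash\Delta$.

By (6) with $a=t$, we have $c(v+(t^2+t)b)=c(v)$ for all $b$. Since $1\in A_{\rm s}$, we also have $c(v+1)=c(v)$. Therefore $[\Delta:\Gamma']\le2$. Equality of covolumes gives $[\Gamma:\Gamma']\le2$. So both $\Gamma$ and $\Delta$ lie in $N_G(\Gamma')$.

An element of $N_G(\Gamma')\cap G_1$ normalizes $\Gamma'\cap\mathbf G(\mathcal O)=M$. Comparing reductions shows that it centralizes $M$. By Lemma 6.2 and its conjugate under the Weyl group, it lies in $U_\theta\cap U_{-\theta}=1$. Thus $N_G(\Gamma')$ is discrete, and so it is a lattice. Minimality of the covolume forces $\Gamma=N_G(\Gamma')=\Delta$.

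This completes the proof of Theorem C. ∎

**Remark.** Simple connectedness cannot be dropped from the integrality statement. The Hecke congruence subgroup $\Gamma_0(t)$ has index $q+1$ in $\mathrm{PGL}_2(\mathbb F_q[t])$ and is normalized by the involution $\left(\begin{smallmatrix}0&1\\t&0\end{smallmatrix}\right)$. Together they generate a lattice whose covolume is $(q+1)/2$ times that of $\mathrm{PGL}_2(\mathbb F_q[t])$. For even $q$ this ratio is not an integer.
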